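\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{{\bf p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\var}{Var}

\begin{document}

\title{Rigidity of random graphs in every abstract rigidity matroid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a random graph is rigid in an arbitrary abstract $d$-rigidity matroid, where $d$ may grow with the number of vertices. For every $p$, the rigidity of $G(n,p)$ breaks down at $d=n(1-\sqrt{1-p})+O(\log n)$. If $p=o(1/\log^2n)$, then asymptotically almost surely $G(n,p)$ is rigid exactly when it has minimum degree at least $d$ and at least $dn-\binom{d+1}2$ edges. If $d$ or $n-d$ is $o(\sqrt n)$, the random graph process becomes rigid at the first step at which both conditions hold. This answers a question of Peled and Peleg, and contains the conjecture of Krivelevich, Lew and Michaeli as a special case. The results apply to every fixed point configuration in general position.
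\end{abstract}
\maketitle

\section{Introduction}

A framework $(G,\p)$ consists of a graph $G$ on $n>d$ vertices and a placement $\p$ of its vertices in $\R^d$. It is infinitesimally rigid if its rigidity matrix, the Jacobian of the squared edge lengths, has rank
\[
r:=dn-\binom{d+1}2 .
\]
For generic $\p$ this depends only on the graph and is equivalent to the rigidity of the framework \cite{AR}. In that case $G$ is called $d$-rigid.

Graver \cite{Graver} axiomatized the matroids that arise in this way. An {\em abstract $d$-rigidity matroid} is a matroid $M$ on the edges of $K_n$ that obeys two gluing axioms. We use only the following two standard consequences of these axioms \cite{GSS,Nguyen}, which the reader may take as the definition. Graphs are identified with their edge sets.
\begin{enumerate}[(R1)]
\item $\rk(K_n)=r$.
\item If $H$ has no edge at $v$, and $X$ is a set of at most $d$ edges at $v$, then $\rk(H\cup X)=\rk(H)+|X|$.
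\end{enumerate}
A graph is {\em $M$-rigid} if its rank is $r$. Examples of such matroids are the generic rigidity matroid, the rigidity matroid of any point configuration in general position, Whiteley's cofactor matroid \cite{Whiteley} and Kalai's hyperconnectivity matroid \cite{Kalai}; see \cite{survey}. In general $M$ need not be representable, nor invariant under permutations of the vertices.

An $M$-rigid graph has minimum degree $\delta(G)\ge d$ and at least $r$ edges. We say that an event holds asymptotically almost surely (a.a.s.) if its probability tends to $1$ as $n\to\infty$, and ask:
\begin{center}
{\em Do these two conditions a.a.s.\ suffice for a random graph, whatever $M$ is?}
\end{center}

For fixed $d$ they do. Lew, Nevo, Peled and Raz \cite{LNPR} proved a hitting-time theorem in this case, extending the planar result of \cite{JSS}, and their proof applies to all abstract rigidity matroids. (For fixed $d$, the rank of sparser random graphs is studied in \cite{Peled}.) Once $d$ is much larger than $\log n$, the edge count is the stronger condition, and Krivelevich, Lew and Michaeli predicted that it is asymptotically decisive for generic rigidity.

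\begin{conjecture}[{\cite[Conjecture 1.11]{KLM}}]\label{conj}
Fix $\eps>0$ and let $p=\omega(\log n/n)$. If $d<(1-\eps)n(1-\sqrt{1-p})$, then $G(n,p)$ is a.a.s.\ $d$-rigid.
\end{conjecture}

Peled and Peleg \cite{PP} showed that the two conditions trade places at $p_c=\frac{2}{1-\log2}\cdot\frac{\log n}n$. They proved that $G\sim G(n,p)$ is a.a.s.\ $\delta(G)$-rigid for $p<(1-\eps)p_c$, and that for $p_c\le p=o(n^{-1/2})$ the largest dimension in which it is rigid is $(1/2+o(1))np$. For larger $p$, Conjecture~\ref{conj} was known up to a constant factor, by work of Jord\'an, Liu and Vill\'anyi \cite{JLV}, who reached $d\sim7n/32$ at $p=1/2$, and of Krivelevich, Lew and Michaeli \cite{KLM2}.

These arguments rest on Henneberg $1$-extensions or on vertex splitting, which are not available in a general abstract rigidity matroid. Peled and Peleg asked whether their theorems nevertheless hold in all such matroids \cite[Section 4]{PP}. They also conjectured that above $p_c$ the edge count determines generic rigidity exactly.

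We answer their question affirmatively, with no restriction on $p$ and with an additive error. Throughout, $1\le d=d(n)<n$, and $M=M_n$ is an arbitrary abstract $d$-rigidity matroid on $K_n$, chosen before the random graph.

\begin{maintheorem}\label{thm:all}
There is an absolute constant $C$ such that for every $p=p(n)$,
\[
\P(G(n,p)\text{ is $M$-rigid})\to
\begin{cases}
1& d\le n(1-\sqrt{1-p})-C\log n,\\
0& d\ge n(1-\sqrt{1-p})+\log n,
\end{cases}
\]
as $n\to\infty$.
\end{maintheorem}

The generic case implies Conjecture~\ref{conj}, since $n(1-\sqrt{1-p})\ge np/2$. Unless the graph is very dense, the error term can be removed altogether.

\begin{maintheorem}\label{thm:exact}
Let $p=o(1/\log^2n)$ and $G\sim G(n,p)$. Then a.a.s.\ $G$ is $M$-rigid if and only if $\delta(G)\ge d$ and $|G|\ge dn-\binom{d+1}2$.
\end{maintheorem}

This covers both regimes of \cite{PP}, as well as the transition between them. We deduce the two theorems from results on the random graph process $G_0\subset G_1\subset\cdots$, in which the edges of $K_n$ arrive in a uniformly random order $e_1,e_2,\dots$, so that $G_m\sim G(n,m)$. Let $\tau_M$ be the first $m$ for which $G_m$ is $M$-rigid, and $\tau_d$ the first $m$ for which $\delta(G_m)\ge d$.

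\begin{maintheorem}\label{thm:hit}
If $\min(d,n-d)=o(\sqrt n)$, then a.a.s.
\[
\tau_M=\max\left(\tau_d,\ dn-\binom{d+1}2\right).
\]
\end{maintheorem}

The range $d=o(\sqrt n)$ is that of \cite{PP}, and in it not a single edge is wasted. In the remaining dimensions we do not obtain the exact hitting time, but we locate it in a short window.

\begin{maintheorem}\label{thm:window}
There is an absolute constant $C_0$ such that if $d\ge C_0\log n$, then with probability at least $1-2n^{-2}$,
\[
0\le\tau_M-\left(dn-\binom{d+1}2\right)\le \left\lceil C_0\min(d,n-d)\log n\right\rceil .
\]
\end{maintheorem}

There are two main ideas. The first gives Theorem~\ref{thm:window}. Call an edge of $G$ a {\em bridge} if it lies in no circuit of $G$. The expected number of bridges measures how fast the expected rank grows with $m$; this identity is familiar from the study of erasure codes \cite{KKMPSU}. On the other hand, a bridge contributes to the rank lost when either of its endpoints is deleted. Comparing the two gives a recursion in $n$, which forces the rank deficiency to decay exponentially beyond $m=r$. The rank contributions of vertices were used for other purposes in \cite{Vil,JLV}. We also mention that abstract rigidity matroids are dual to symmetric tensor matroids \cite{JT}, and that erasure thresholds for tensor products of linear codes were found in \cite{PSZ}.

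For Theorem~\ref{thm:hit} we follow the plan of \cite{LNPR,PP}: show that the closure of the graph is dense, find a large clique in it, and absorb the other vertices by expansion. The middle step cannot be done deterministically here, because a dense closed graph may have no large clique. The second idea is that dense closed graphs are so {\em few} that a union bound over them is possible.

\subsection{Non-generic frameworks and global rigidity}
A placement $\p$ is in general position if every $d+1$ of its points are affinely independent. The rigidity matrix of $(K_n,\p)$ then satisfies (R1) and (R2), although its matroid may differ from the generic one. For instance, $K_{3,3}$ is $2$-rigid but has an infinitesimal flex when it is placed on a conic. Our theorems give the following.

\begin{theorem}
For each $n$, fix $n$ points in general position in $\R^d$. Theorems~\ref{thm:all}--\ref{thm:window} hold for the infinitesimal rigidity of a random graph drawn on these points.
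\end{theorem}

Generic global rigidity in $\R^d$ implies $d$-rigidity, and is implied by $(d+1)$-rigidity \cite{Jordan}. Hence Theorem~\ref{thm:all} also holds for generic global rigidity, with $C+1$ in place of $C$.

Section~\ref{sec:prel} collects what we need about matroids and random graphs, including the count of closed graphs. The main theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:open} describes what remains open.

\section{Preliminaries}\label{sec:prel}

\subsection{Abstract rigidity matroids}
Write $V=[n]$, $N=\binom n2$ and $r_t=dt-\binom{d+1}2$. Thus $r=r_n\ge dn/2$ and $N-r=\binom{n-d}2$. The complete graph on $U\subseteq V$ is denoted by $K_U$, and $G[U]=G\cap K_U$. The closure $\cl(G)$ consists of the edges $e$ with $\rk(G+e)=\rk(G)$, and $G$ is {\em closed} if $\cl(G)=G$. An edge of $G$ is a bridge if and only if deleting it lowers the rank.

\begin{fact}\label{fct}
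\begin{enumerate}[(i)]
\item If $|U|\ge d$, then $\rk(K_U)=r_{|U|}$.
\item Every vertex of a circuit has degree at least $d+1$ in it.
\item If $A$ is a clique of a closed graph $F$, and $v\notin A$ has at least $d$ neighbors in $A$, then $A\cup\{v\}$ is a clique of $F$.
\item An $M$-rigid graph has minimum degree at least $d$. A graph with fewer than $n-d$ non-edges is $M$-rigid.
\end{enumerate}
\end{fact}

\begin{proof}
Add the vertices one by one, starting with those of $U$. By (R2), the $i$-th vertex raises the rank of the complete graph by at least $\min(i-1,d)$. These numbers sum to $r$, so by (R1) equality holds at every step. This proves (i). Item (ii) is immediate from (R2). For (iii), the graph $K_A$ together with $d$ edges from $v$ to $A$ has rank $r_{|A|+1}$, so it spans $K_{A\cup\{v\}}$.

The first part of (iv) follows from $\rk(G)\le r_{n-1}+\deg(v)$. For the second part, an endpoint of a non-edge has degree at least $d$. Delete it, and use induction on $n$ and (R2).
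\end{proof}

\subsubsection{Counting closed graphs}
The next lemma says that the dense part of a closed graph is almost determined by what it looks like near a small set of vertices.

\begin{lemma}\label{lem:count}
Let $0<\eps<1$, let $D\ge0$ be an integer, and let $S,A\subseteq V$ be disjoint, with $\sigma:=|S|\ge12d/\eps^2$. Let $F$ range over the closed graphs that have at most $D$ non-edges inside $S$, and in which every vertex of $A$ has at least $\eps\sigma$ neighbors in $S$. Then the number of distinct graphs $F[S\cup A]$ is at most
\[
(n^52^\sigma)^D L^n,\qquad\text{where }L=\begin{cases}1&\eps\ge2/3,\\ 2/\eps&\text{otherwise.}\end{cases}
\]
Each of these graphs has rank at least $d|A|$.
\end{lemma}

\begin{proof}
For $v\in A$, let $E_v$ be the set of edges of $F$ from $v$ to $S$. Since $|E_v|\ge d$, adding $E_v$ to a graph that has no edge at $v$ raises the rank by at least $d$. This gives the last assertion.

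Start with $X=\emptyset$ and $W=F[S]$. As long as some $v\in A\setminus X$ satisfies $\rk(W\cup E_v)>\rk(W)+d$, add $v$ to $X$ and $E_v$ to $W$. The quantity $r_{|S\cup X|}-\rk(W)$ is non-negative by Fact~\ref{fct}(i). It is at most $D$ initially, and it decreases at every step. So the procedure stops with $|X|\le D$. There are at most $n^{2D}$ possibilities for $F[S]$, and at most $(n2^\sigma)^D$ for $X$ and the sets $E_v$, $v\in X$. Fix these, and with them $W$.

Let $v\in A\setminus X$. Call a set $Z$ of edges from $v$ to $S$ {\em tight} if it is inclusion-maximal subject to $\rk(W\cup Z)=\rk(W)+d$. The set $E_v$ is tight, because the procedure has stopped and $\cl(W\cup E_v)\subseteq F$.

Two distinct tight sets $Z,Z'$ share fewer than $d$ edges. Indeed, otherwise (R2) gives $\rk(W\cup(Z\cap Z'))\ge\rk(W)+d$. By submodularity $\rk(W\cup Z\cup Z')\le\rk(W)+d$, contradicting maximality.

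As in the Johnson bound, it follows that at most $L$ tight sets have size at least $\eps\sigma$. If $\eps\ge2/3$, two such sets would share at least $\sigma/3\ge d$ edges. In general, $\ell=\lfloor2/\eps\rfloor+1\le3/\eps$ such sets would cover at least $\ell\eps\sigma-\binom\ell2d>\sigma$ edges, while there are only $\sigma$ pairs between $v$ and $S$. Thus there are at most $L^n$ possibilities for the sets $E_v$, $v\in A\setminus X$.

Finally, $W\cup\bigcup_{v\in A}E_v$ has rank at least $r_{|S\cup A|}-D$. So it can be extended by at most $D$ edges to a subgraph $W'$ of $F[S\cup A]$ that spans $F[S\cup A]$. There are at most $n^{2D}$ choices for these edges, and $F[S\cup A]=\cl(W')[S\cup A]$.
\end{proof}

\subsection{Concentration inequalities}
Let $Y$ be binomial or hypergeometric with mean $\mu>0$. We use Chernoff's inequalities in the form
\begin{equation}\label{eq:cher}
\P(Y\le\mu-x)\le e^{-x^2/(2\mu)},\qquad \P(Y\ge x)\le(e\mu/x)^x\qquad(x>0),
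\end{equation}
along with the bounds $\var Y\le\mu$ and $\E e^{\lambda Y}\le\exp(\mu(e^\lambda-1))$; see \cite[Chapter 2]{JLR}. We also need Azuma's inequality. If $Z_1,\dots,Z_m$ are indicators adapted to a filtration, and $\pi_i$ is the conditional mean of $Z_i$ given the past, then
\begin{equation}\label{eq:azuma}
\P\Big(\sum_i(Z_i-\pi_i)\ge\eps m\Big)\le e^{-\eps^2m/2}.
\end{equation}

\subsection{Minimum degree in the random graph process}
By \eqref{eq:cher}, for large $n$,
\begin{equation}\label{eq:mindeg}
np\ge10(d+\log n)\quad\Longrightarrow\quad\P(\Bin(n-1,p)<d)\le n^{-3}.
\end{equation}
The following is a hitting-time version of the expansion property used in \cite{PP}.

\begin{lemma}\label{lem:expand}
Let $d=o(\sqrt n)$ and $\tau=\max(\tau_d,r)$. Then a.a.s.\ $\tau\ge0.4n\log n$, and every set $B$ with $1\le|B|\le10^{-5}n$ contains a vertex that has at least $d$ neighbors outside $B$ in $G_\tau$.
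\end{lemma}

\begin{proof}
The first statement holds because the last isolated vertex a.a.s.\ disappears at time $(1/2+o(1))n\log n$ \cite{JLR}. For the second, generate the process by independent uniform labels in $[0,1]$, and let $G^p\sim G(n,p)$ consist of the edges with label at most $p$. Put $p_+=10(d+\log n)/n$. By \eqref{eq:cher} and \eqref{eq:mindeg}, a.a.s.\ $G_\tau\subseteq G^{p_+}$. Write $b=|B|$.

Suppose first that $d\ge100\log n$, and put $p_-=1.9d/n$. A.a.s.\ $|G^{p_-}|\le r$, and then $G^{p_-}\subseteq G_\tau$. In $G^{p_-}$, the numbers of neighbors outside $B$ of the vertices of $B$ are independent binomials with mean at least $1.8d$. Each is less than $d$ with probability at most $e^{-d/6}\le n^{-2}$. The union bound $\sum_bn^bn^{-2b}\to0$ settles this case.

Now let $d<100\log n$, and define $p_-$ by $\P(\Bin(n-1,p_-)<d)=n^{-0.9}$. Then $p_-<p_+\le1010\log n/n$, and for every $b\ge 1$,
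\begin{equation}\label{eq:bin}
\P(\Bin(n-b,p_-)<d)\le n^{-0.9}(1-p_-)^{-(b-1)}.
\end{equation}
The expected number of vertices of degree less than $d$ in $G^{p_-}$ is $n^{0.1}$. By \eqref{eq:bin} with $b=2$, two given vertices both have such a degree with probability at most $(1+o(1))n^{-1.8}$. By Chebyshev's inequality, a.a.s.\ $\delta(G^{p_-})<d$, and again $G^{p_-}\subseteq G_\tau$.

Suppose that $G^{p_-}\subseteq G_\tau\subseteq G^{p_+}$ and that $B$ violates the statement. Then every vertex of $B$ has fewer than $d$ neighbors outside $B$ in $G^{p_-}$. Since $\delta(G_\tau)\ge d$, it also has a neighbor inside $B$, so $B$ spans at least $b/2$ edges of $G^{p_+}$. These two events depend on disjoint sets of labels. For $b\le10^{-5}n$ the right side of \eqref{eq:bin} is at most $n^{-0.8}$. Hence the probability that both events occur for some $B$ is at most
\[
\sum_{b\ge1}\left(\frac{en}b\cdot n^{-0.8}\sqrt{ebp_+}\right)^b\le\sum_{b\ge1}\left(O\big(n^{-0.3}\sqrt{\log n}\big)\right)^b\to0.\qedhere
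\]
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Deleting a random vertex}
We begin with a deterministic inequality.

\begin{lemma}\label{lem:delete}
Let $G$ be a graph on a set $U$ of $t>d$ vertices. Let $b$ be the number of its bridges, and let $B$ be the set of vertices of $U$ that lie in no circuit of $G$. Then
\[
\sum_{v\in U}\big(r_{t-1}-\rk(G-v)\big)\ge t\big(r_t-\rk(G)\big)+2b-d|B|.
\]
\end{lemma}

\begin{proof}
Let $b_v$ be the number of bridges at $v$. Deleting them lowers the rank by $b_v$. If $v\notin B$, at least $d+1$ edges at $v$ remain by Fact~\ref{fct}(ii), and by (R2) deleting those lowers the rank by at least $d$ more. So
\[
\rk(G)-\rk(G-v)\ge b_v+d-d\cdot\mathbf 1_{v\in B}.
\]
Sum over $v$, using $\sum_vb_v=2b$ and $r_t-r_{t-1}=d$.
\end{proof}

\begin{lemma}\label{lem:decay}
Let $d\ge10^5\log n$, $w=\min(d,n-d)$ and $\lambda=1/(300w)$. Then for every $0\le m\le N$,
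\[
\E\big(r-\rk(G_m)\big)\le n^2e^{-\lambda(m-r)}+n^{-2}.
\]
\end{lemma}

\begin{proof}
For $U\subseteq V$ of size $t>d$, let $\Phi_U(m)$ be the expectation of $r_t-\rk(G)$, where $G$ is a uniformly random graph on $U$ with $m$ edges. This is a non-negative, non-increasing function of $m$. Put $\eta=n^{-3}$. We prove by induction on $t$ that
\begin{equation}\label{eq:ind}
\Phi_U(m)\le\beta_t(m)+t\eta,\qquad\text{where }\beta_t(m)=n^2e^{-\lambda(m-r_t)}.
\end{equation}
This is trivial for $m\le r_t$, and in particular for $t=d+1$. So let $t\ge d+2$, and write $\Phi=\Phi_U$ and $\beta=\beta_t$. Let
\[
m_1=\min\left(\tbinom t2,\lfloor3dt/2\rfloor\right),
\]
and note that $m_1>r_t$. Fix $m$ with $r_t<m\le m_1$, and set
\[
s=2m/t\in(d,3d],\qquad g=s-24d/25\ge1 .
\]
Our goal is the recursion
\begin{equation}\label{eq:rec}
\Phi(m)+g\big(\Phi(m-1)-\Phi(m)\big)\le(1+\lambda g)\beta(m)+(t-\tfrac12)\eta .
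\end{equation}

\smallskip
{\em The bridges.} Call $G$ {\em typical} if
\begin{enumerate}[(a)]
\item every set of $x\le t/12$ vertices spans at most $dx/2$ edges, and
\item every set of $x\le11t/12$ vertices meets at least $25sx/48$ edges.
\end{enumerate}
In (a) the expected number of edges is at most $sx^2/(2t)\le dx/8$. In (b) it is at least $sx(1-x/(2t))\ge13sx/24$. By \eqref{eq:cher}, a given set violates (a) with probability at most $(e/4)^{dx/2}$, and (b) with probability at most $e^{-sx/2496}$. Therefore
\[
d\cdot\P(G\text{ is not typical})\le2d\sum_{x\ge1}\big(ne^{-d/2496}\big)^x\le\eta/2 .
\]

Let $b$ and $B$ be as in Lemma~\ref{lem:delete}. Since $m>r_t$, the graph $G$ contains a circuit. If $G$ is typical, this circuit has more than $t/12$ vertices, by (a) and Fact~\ref{fct}(ii), so $|B|\le11t/12$. Every edge meeting $B$ is a bridge, whence $b\ge25s|B|/48$ by (b). Thus $2b-d|B|\ge2bg/s$ for typical $G$. For any other $G$ we have $2b-d|B|\ge2bg/s-dt$.

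Deleting a uniformly random edge shows that $\E b=m(\Phi(m-1)-\Phi(m))$. Taking expectations in Lemma~\ref{lem:delete} and dividing by $t$, we obtain
\begin{equation}\label{eq:half}
\Phi(m)+g\big(\Phi(m-1)-\Phi(m)\big)\le\frac1t\sum_{v\in U}\E\big(r_{t-1}-\rk(G-v)\big)+\frac\eta2 .
\end{equation}

\smallskip
{\em The deleted vertex.} The degree $J$ of $v$ is hypergeometric with mean $s$. Given $J$, the graph $G-v$ is uniform with $m-J$ edges. By the induction hypothesis,
\[
\E\big(r_{t-1}-\rk(G-v)\big)\le\beta(m)\,\E e^{\lambda(J-d)}+(t-1)\eta .
\]
So \eqref{eq:rec} follows from \eqref{eq:half} once we show that
\[
\E e^{\lambda(J-d)}\le1+\lambda(s-d)+\lambda d/25=1+\lambda g .
\]
Write $c=1/300$, and recall that $e^y\le1+y+y^2$ for all $y\le1$.

If $w=d$, then $\E e^{\lambda(J-d)}\le e^y$ with $y=\lambda(s-d)+\lambda^2s$. Here $\lambda^2s\le3c^2$ and $0\le y\le3c$. Hence $e^y\le1+\lambda(s-d)+12c^2$, and $12c^2=\lambda d/25$.

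If $w=n-d\le d$, then $J-d\le w$, so $\lambda(J-d)\le c$ and $0\le s-d\le w$. Hence
\[
\E e^{\lambda(J-d)}\le1+\lambda(s-d)+\lambda^2(w^2+3d),
\]
and $\lambda(w^2+3d)\le4cd\le d/25$. This proves \eqref{eq:rec}.

\smallskip
{\em Solving the recursion.} We first claim that $\Phi(m_1)\le t\eta$. If $m_1=\binom t2$, then $\Phi(m_1)=0$. Otherwise $m_1-r_t\ge dt/2$, so at $m=m_1$ we have
\[
(1+\lambda g)\beta(m_1)\le n^3e^{-d/600}\le\eta/2,
\]
and the claim follows from \eqref{eq:rec}. By monotonicity, \eqref{eq:ind} holds for all $m\ge m_1$.

Now suppose that \eqref{eq:ind} holds for some $m$ with $r_t<m\le m_1$. By \eqref{eq:rec},
\begin{align*}
\Phi(m-1)&\le\Big(1-\frac1g\Big)\big(\beta(m)+t\eta\big)+\frac{(1+\lambda g)\beta(m)+t\eta}g\\
&=(1+\lambda)\beta(m)+t\eta\le\beta(m-1)+t\eta .
\end{align*}
Downward induction on $m$ completes the proof of \eqref{eq:ind}. The lemma is the case $U=V$.
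\end{proof}

\subsection{A large clique in the closure}
In this subsection $d=o(\sqrt n)$, and
\[
m=\max\big(r,\lceil0.4n\log n\rceil\big),\qquad s=2m/n,\qquad F=\cl(G_m),\qquad h=|F|/N .
\]
For large $n$ we have $s\ge\max(d,0.8\log n)$. Moreover $s=o(\sqrt n)$, $m=o(N)$ and $dn\le(1+o(1))m$.

Since $m$ may be exactly $r$, there are no spare edges with which to force the closure to be dense. We use instead that the circuits of $G_m$ are large.

\begin{lemma}\label{lem:dense}
For every fixed $0<\eps<1$ we have $\P(h<\eps)\le800\eps+o(1)$.
\end{lemma}

\begin{proof}
We claim that a.a.s.\ either $G_m$ is $M$-rigid, or at least $m/400$ of its edges are not bridges. This is clear if $m\ge2r$, as there are at most $r$ bridges.

If $m<2r$, then $s<4d$, and so $d\to\infty$. By \eqref{eq:cher}, the expected number of sets of $1\le x\le n/100$ vertices that span at least $dx/2$ edges is at most
\[
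\sum_{x\le n/100}\left(\frac{en}x\Big(\frac{4ex}n\Big)^{d/2}\right)^x\le\sum_{x\ge1}\left(4e^2\Big(\frac{4e}{100}\Big)^{d/2-1}\right)^x\to0 .
\]
By Fact~\ref{fct}(ii), a.a.s.\ every circuit in $G_m$ therefore has at least $dn/200\ge m/400$ edges. If $G_m$ is not $M$-rigid, then it contains a circuit, because $m\ge r$. This proves the claim.

Given $G_m$, the last edge $e_m$ is uniformly distributed in $G_m$. It fails to be a bridge exactly when $e_m\in\cl(G_{m-1})$. Since $\cl(G_{m-1})\subseteq F$, and $h=1$ if $G_m$ is $M$-rigid,
\[
\frac{\P(h<\eps)-o(1)}{400}\le\P\big(|\cl(G_{m-1})|<\eps N,\ e_m\in\cl(G_{m-1})\big)\le\frac{\eps N}{N-m}\le2\eps .\qedhere
\]
\end{proof}

In \cite{PP}, the closure is examined after contracting each of the cliques $K_A$. In the next proof we contract each of the graphs counted in Lemma~\ref{lem:count}.

\begin{lemma}\label{lem:full}
For every fixed $\theta>0$, a.a.s.\ $h\ge1-\theta$.
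\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dense}, it suffices to show that for every fixed $0<\eps<1/2$, a.a.s.\ $h(1-h)\le8\eps$. Put $\sigma=\lceil12s/\eps^2\rceil$.

Given any closed graph $F'$, let $A(F')$ be the set of its vertices of degree at least $2\eps n$. A given vertex of $A(F')$ has fewer than $\eps\sigma$ neighbors in a random $\sigma$-set with probability at most $e^{-\eps\sigma/4}\le n^{-2}$. So we may fix a $\sigma$-set $S$ in which every vertex of $A(F')$ has at least $\eps\sigma$ neighbors. Let $H(F')=F'[S\cup A(F')]$, and let $\mathcal H$ be the family of all these graphs. Lemma~\ref{lem:count}, with $D=\sigma^2$, gives $\rk H(F')\ge d(|A(F')|-\sigma)$ and
\[
|\mathcal H|\le n^\sigma2^n(n^52^\sigma)^{\sigma^2}(2/\eps)^n=e^{O(s^3+n)}=e^{o(m)} .
\]

For $H\in\mathcal H$ and $i\le m$, let $Z_i$ indicate the event $e_i\in\cl(H\cup G_{i-1})$. Its conditional probability given $e_1,\dots,e_{i-1}$ is $\pi_i\le|\cl(H\cup G_{i-1})|/(N-m)$. By \eqref{eq:azuma} and the union bound, a.a.s.\ every $H\in\mathcal H$ satisfies
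\[
\rk(H\cup G_m)=\rk(H)+m-\sum_iZ_i\ge\rk(H)+(1-\eps)m-\sum_i\pi_i .
\]
Apply this to $H=H(F)$, and write $|A(F)|=\alpha n$. As $H\subseteq F$, every $\pi_i$ is at most $h+o(1)$. Consequently
\[
dn\ge\rk(H\cup G_m)\ge\alpha dn-d\sigma+(1-\eps-h-o(1))m .
\]
Since $dn\le(1+o(1))m$ and $d\sigma=o(m)$, this gives $\alpha\le h+\eps+o(1)$. On the other hand, at most $2\eps n^2$ edges of $F$ have an endpoint outside $A(F)$, so $h\le\alpha^2+4\eps+o(1)$. Together these yield $h\le h^2+8\eps$ for large $n$.
\end{proof}

When $d$ is large, density $1-o(1)$ does not yet guarantee a clique on $d$ vertices. We need a second union bound, in which the number of closed graphs is compared with the number of their non-edges.

\begin{lemma}\label{lem:clique}
A.a.s.\ $F$ contains a clique on at least $(1-10^{-5})n$ vertices.
\end{lemma}

\begin{proof}
Put $\gamma=10^{-6}$ and $\sigma=\lceil100s\rceil$. Consider any closed graph $F'$ with at most $\gamma^2N$ non-edges. Let $U$ be the set of its vertices that have at most $\gamma n$ non-neighbors, so that $|U|\ge(1-\gamma)n$. Let $u$ be the number of non-edges of $F'$ inside $U$.

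Choose a random $\sigma$-set $S\subseteq U$. A vertex of $U$ has at least $0.9\sigma$ neighbors in $S$ in expectation. It has fewer than $2\sigma/3$ with probability at most $e^{-0.03\sigma}\le n^{-2}$. By Markov's inequality, with probability at least $1/2$ the set $S$ contains at most $8u\sigma^2/n^2$ non-edges. So for some $S$, Lemma~\ref{lem:count} applies with $A=U\setminus S$, $\eps=2/3$, $L=1$ and $D=\lfloor8u\sigma^2/n^2\rfloor$.

There are at most $(e/\gamma)^{\gamma n}\le e^{n/100}$ choices for $U$. Hence, for a given $u$, the number of pairs $(U,F'[U])$ is at most
\[
e^{n/100}\,n^\sigma(n^52^\sigma)^{8u\sigma^2/n^2}=\exp\left(\frac n{100}+o(n)+o\Big(\frac{us}n\Big)\right),
\]
where we used $\sigma^3=o(sn)$. For each such pair, $G_m$ avoids the $u$ non-edges of $F'[U]$ with probability at most $(1-m/N)^u\le e^{-us/n}$. If $u\ge n^2/(32d)$, then $us/n\ge n/32$, and the product of the two bounds is at most $e^{-n/100}$. Summing over $u$, we find that a.a.s.\ $G_m$ is contained in no $F'$ with $u\ge n^2/(32d)$.

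By Lemma~\ref{lem:full}, a.a.s.\ $F$ itself has at most $\gamma^2N$ non-edges. As $F$ contains $G_m$, its parameters a.a.s.\ satisfy $u<n^2/(32d)$. By Tur\'an's theorem, $F[U]$ then has a clique of size at least $|U|^2/(2u+|U|)\ge2d$. Let $Q\subseteq U$ be a clique of size $2d$. At most $2d\gamma n$ non-edges meet $Q$, so all but at most $2\gamma n$ of the vertices outside $Q$ have at least $d$ neighbors in $Q$. By Fact~\ref{fct}(iii), these vertices form a clique together with $Q$.
\end{proof}

\subsection{Proofs of main theorems}
We prove the statements about the process first.

\begin{proof}[Proof of Theorem \ref{thm:window}]
Take $C_0=10^5$. Clearly $\tau_M\ge r$. If $m\le N$ and $m\ge r+C_0\min(d,n-d)\log n$, then by Lemma~\ref{lem:decay} and Markov's inequality, $G_m$ fails to be $M$-rigid with probability at most $2n^{-2}$. If there is no such $m$, the upper bound follows from $\tau_M\le N$.
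\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hit}]
We always have $\tau_M\ge\tau:=\max(\tau_d,r)$, by Fact~\ref{fct}(iv). Passing to subsequences, we may assume that either $d=o(\sqrt n)$ or $n-d=o(\sqrt n)$.

Let $d=o(\sqrt n)$, and assume the conclusions of Lemmas~\ref{lem:expand} and \ref{lem:clique}. Then $\tau\ge m$, where $m$ is as in the previous subsection. So a largest clique $A$ of $\cl(G_\tau)$ misses at most $10^{-5}n$ vertices. If $A\ne V$, then some vertex outside $A$ has at least $d$ neighbors in $A$, and Fact~\ref{fct}(iii) gives a larger clique. Hence $A=V$, and $G_\tau$ is $M$-rigid.

Now let $k=n-d=o(\sqrt n)$. It suffices to show that $G_r$ is a.a.s.\ $M$-rigid. We may assume $k\ge2$, as otherwise $r=N$. If $G_r$ is not $M$-rigid, then by Fact~\ref{fct}(iv) its closure misses at least $k$ of the $\binom k2$ remaining edges. Therefore
\[
\P\big(e_{r+1}\notin\cl(G_r)\big)\ge\frac2k\,\P(G_r\text{ is not $M$-rigid}).
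\]
The left side is the probability that $e_{r+1}$ is a bridge of $G_{r+1}$. This graph contains a circuit, which has at least $\binom{d+2}2$ edges by Fact~\ref{fct}(ii). So it has at most $N-\binom{d+2}2\le kn$ bridges, and the left side is at most $kn/r\le2k/d$. Thus $G_r$ fails to be $M$-rigid with probability at most $k^2/d\to0$.
\end{proof}

For the remaining two theorems, we sample $G\sim G(n,p)$ by stopping the process at an independent $\Bin(N,p)$ time. Then $G$ is $M$-rigid if and only if $|G|\ge\tau_M$.

\begin{proof}[Proof of Theorem \ref{thm:all}]
Put $\kappa=n\sqrt{1-p}$ and $k=n-d$, and let $Y$ be the number of non-edges of $G$. Then $|G|-r=\binom k2-Y$. Also $(\kappa^2-\kappa)/2\le\E Y\le\kappa^2/2$ and $\var Y\le\kappa^2/2$.

If $k\le\kappa-\log n$, then
\[
\binom k2\le\frac{\kappa(\kappa-\log n)}2\le\E Y-\frac{\kappa(\log n-1)}2 .
\]
By Chebyshev's inequality, a.a.s.\ $|G|<r$, and $G$ is not $M$-rigid.

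Suppose that $k\ge\kappa+C\log n$, where $C=10(C_0+1)$. Then
\[
\binom k2-C_0k\log n\ge\frac{(\kappa+\log n)^2}2\ge\E Y+\kappa\log n,
\]
so by Chebyshev's inequality a.a.s.\ $|G|\ge r+C_0k\log n$. If $d\ge C_0\log n$, we are done by Theorem~\ref{thm:window}. Otherwise
\[
np\ge n-\kappa\ge C\log n\ge10(d+\log n).
\]
Then a.a.s.\ $\delta(G)\ge d$ by \eqref{eq:mindeg}, and we are done by Theorem~\ref{thm:hit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
The two conditions are necessary, so we must show that a.a.s.\ they do not both hold while $G$ fails to be $M$-rigid. If $d<C_0\log n$, this follows from Theorem~\ref{thm:hit}. If $d>4np$, then $\E|G|\le r/4$, and a.a.s.\ $|G|<r$ by \eqref{eq:cher}.

In the remaining case $C_0\log n\le d\le4np=o(n/\log^2n)$. By Theorem~\ref{thm:window}, it is enough to show that a.a.s.\ $|G|$ lies outside the interval $[r,\,r+C_0d\log n]$. For $1\le j\le N/2$, the probability $\P(\Bin(N,p)=j)$ is maximized at $p=j/N$, where it is $O(j^{-1/2})$ by Stirling's formula. Since $r\ge dn/2$, the probability that $|G|$ lies in the interval is
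\[
O\left(\frac{d\log n}{\sqrt{dn}}\right)=O\left(\sqrt{d/n}\,\log n\right)\to0 .\qedhere
\]
\end{proof}

\section{Discussion and open problems}\label{sec:open}

\begin{enumerate}
\item We expect that $\tau_M=\max(\tau_d,r)$ holds a.a.s.\ for every $d$ and every abstract $d$-rigidity matroid, but we have proved this only for $\min(d,n-d)=o(\sqrt n)$. For small $d$ the limitation comes from Lemma~\ref{lem:count}. Its encoding allows on the order of $d^2$ exceptional vertices, and it saves nothing once every vertex may be exceptional.

\item Can the factor $\log n$ be removed from Theorem~\ref{thm:window}? A window of length $O(\min(d,n-d))$, in probability, would extend Theorem~\ref{thm:exact} to all $p=o(1)$. For constant $p$ it would reduce the error in Theorem~\ref{thm:all} to a bounded number of dimensions.

\item Our bounds are uniform in $M$, but $M$ has to be chosen before the graph. For which $d$ and $p$ is $G(n,p)$ a.a.s.\ rigid in all abstract $d$-rigidity matroids simultaneously?
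\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AR} L.~Asimow and B.~Roth. The rigidity of graphs. {\em Trans. Amer. Math. Soc.}, 245:279--289, 1978.

\bibitem{survey} J.~Cruickshank, B.~Jackson, T.~Jord\'an, and S.~Tanigawa. Rigidity of graphs and frameworks: a matroid theoretic approach. arXiv:2508.11636.

\bibitem{Graver} J.~E. Graver. Rigidity matroids. {\em SIAM J. Discrete Math.}, 4:355--368, 1991.

\bibitem{GSS} J.~Graver, B.~Servatius, and H.~Servatius. {\em Combinatorial Rigidity}. Amer. Math. Soc., 1993.

\bibitem{JSS} B.~Jackson, B.~Servatius, and H.~Servatius. The 2-dimensional rigidity of certain families of graphs. {\em J. Graph Theory}, 54:154--166, 2007.

\bibitem{JT} B.~Jackson and S.~Tanigawa. Symmetric tensor matroids, dual rigidity matroids, and the maximality conjecture. arXiv:2503.14780.

\bibitem{JLR} S.~Janson, T.~{\L}uczak, and A.~Ruci\'nski. {\em Random Graphs}. Wiley, 2000.

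\bibitem{Jordan} T.~Jord\'an. Extremal problems and results in combinatorial rigidity. In {\em Proc. Hungarian--Japanese Symposium on Discrete Mathematics and Its Applications}, 2017.

\bibitem{JLV} T.~Jord\'an, X.~Liu, and S.~Vill\'anyi. Degree sum conditions for graph rigidity. arXiv:2510.25689.

\bibitem{Kalai} G.~Kalai. Hyperconnectivity of graphs. {\em Graphs Combin.}, 1:65--79, 1985.

\bibitem{KLM} M.~Krivelevich, A.~Lew, and P.~Michaeli. Rigid partitions: from high connectivity to random graphs. arXiv:2311.14451.

\bibitem{KLM2} M.~Krivelevich, A.~Lew, and P.~Michaeli. Combinatorial sufficient conditions for graph rigidity and applications to random graphs. arXiv:2602.23713.

\bibitem{KKMPSU} S.~Kudekar, S.~Kumar, M.~Mondelli, H.~D. Pfister, E.~\c{S}a\c{s}o\u{g}lu, and R.~Urbanke. Reed--Muller codes achieve capacity on erasure channels. {\em IEEE Trans. Inform. Theory}, 63:4298--4316, 2017.

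\bibitem{LNPR} A.~Lew, E.~Nevo, Y.~Peled, and O.~E. Raz. Sharp threshold for rigidity of random graphs. {\em Bull. Lond. Math. Soc.}, 55:490--501, 2023.

\bibitem{Nguyen} V.-H. Nguyen. On abstract rigidity matroids. {\em SIAM J. Discrete Math.}, 24:363--369, 2010.

\bibitem{Peled} Y.~Peled. On the $d$-rigidity phase transition in random graphs. arXiv:2605.25711.

\bibitem{PP} Y.~Peled and N.~Peleg. On the rigidity of random graphs in high-dimensional spaces. arXiv:2412.13127.

\bibitem{PSZ} H.~D. Pfister, O.~Sprumont, and G.~Z\'emor. Classical tensor codes and quantum Tanner codes achieve capacity on erasure channels. arXiv:2611.14087.

\bibitem{Vil} S.~Vill\'anyi. Every $d(d+1)$-connected graph is globally rigid in $\R^d$. {\em J. Combin. Theory Ser. B}, 173:1--13, 2025.

\bibitem{Whiteley} W.~Whiteley. Some matroids from discrete applied geometry. In {\em Matroid Theory}, Contemp. Math. 197, pages 171--311. Amer. Math. Soc., 1996.

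\end{thebibliography}

\end{document}
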